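# Chains of continua as universal minimal flows: the Lelek fan, the pseudo-arc, and Uspenskij's question

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bartošová and Kwiatkowska proved that the universal minimal flow of the homeomorphism group of the Lelek fan is a space of maximal chains of subcontinua. We extend their theorem to groups of homeomorphisms of a pointed continuum that satisfy two axioms. Applied to the pseudo-arc $P$, the extension shows that $P$ is the universal minimal flow of $\mathrm{Homeo}(P)$. This answers a question of Uspenskij. For the Lelek fan, we also determine all minimal flows and show that they are strongly proximal.

## 1. Introduction

A *flow* of a topological group $G$ is a continuous action of $G$ on a nonempty compact Hausdorff space. The *universal minimal flow* is the unique minimal flow that has a continuous $G$-map to every flow. If it is a point, $G$ is *extremely amenable*. Homeomorphism groups carry the topology of uniform convergence.

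### Previous results

Pestov [14] proved that $\mathrm{Homeo}_+[0,1]$ is extremely amenable. Bartošová and Kwiatkowska [2] proved that, for the Lelek fan $L$, the universal minimal flow of $\mathrm{Homeo}(L)$ is the space $Y$ of maximal chains of subcontinua containing the top of $L$.

Their work was motivated by Uspenskij's question [15]: is the pseudo-arc $P$ the universal minimal flow of $\mathrm{Homeo}(P)$?

Later work proved non-metrizability of the universal minimal flow for many manifolds and other Peano continua [8, 3], and for pseudo-solenoids [11, 5]. Iyer [11] characterized extreme amenability of groups of homeomorphisms of continua by an approximate Ramsey property. In July 2026, Boroński and Kwiatkowska [5] recorded that Uspenskij's question was open, and that even metrizability of the universal minimal flow of $\mathrm{Homeo}(P)$ was unknown.

### New results

Let $(X,d)$ be a nondegenerate continuum and let $o\in X$. We also write $d$ for the supremum metric on maps. Let $\mathcal C(X)$ be the space of subcontinua of $X$, with the Hausdorff metric $d_H$.

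An *order arc* is a nonempty compact connected subset of $\mathcal C(X)$ that is linearly ordered by inclusion. Order arcs form a compact space in the Hausdorff metric. Those running from $\{o\}$ to $X$ are exactly the maximal chains of subcontinua containing $o$.

Let $G$ be a group of homeomorphisms of $X$ fixing $o$. Let $M$ be a set of continuous self-maps of $X$ fixing $o$. Assume that $GMG\subseteq M$, and that $M$ contains the identity and the constant map $\mathbf 0$ with value $o$. Consider two axioms.

**(H) Homogeneity.** For every $\varepsilon>0$ there is $\delta(\varepsilon)>0$ such that, whenever $u,v\in M$ and $d_H(uX,vX)<\delta(\varepsilon)$, some $g\in G$ satisfies $d(ug,v)<\varepsilon$.

**(J) Joins.** There is a binary operation $*$ on $M$ such that, for all $g\in G$ and $u,v,u',v'\in M$,
$$g(u*v)=(gu)*(gv),\qquad (u*v)X\supseteq uX\cup vX,$$
$$d(u*v,u'*v')\le\max\{d(u,u'),d(v,v')\}.$$

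Let $\mathcal A$ be the closure of $\{uX:u\in M\}$ in $\mathcal C(X)$. Let $\Lambda$ be the compact $G$-space of order arcs from $\{o\}$ to $X$ that are contained in $\mathcal A$.

**Theorem A.** *If (H) and (J) hold and $\Lambda\neq\emptyset$, then $\Lambda$ has a continuous $G$-map to every $G$-flow. Hence every minimal subflow of $\Lambda$ is the universal minimal flow of $G$.*

**Theorem B.** *Point stabilizers in $\mathrm{Homeo}(P)$ are extremely amenable, and the universal minimal flow of $\mathrm{Homeo}(P)$ is the evaluation action on $P$. The only minimal flows are $P$ and the point.*

For the Lelek fan and $k\ge1$, define a relation $R_k$ on $Y$ as follows. Put $(C,D)\in R_k$ if $C$ and $D$ have a common member $K$ that meets at most $k$ legs of $L$, and have the same members above $K$.

**Theorem C.** *Up to isomorphism, the minimal flows of $\mathrm{Homeo}(L)$ are exactly the point and the flows*
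$$Y=Y/R_1\longrightarrow Y/R_2\longrightarrow Y/R_3\longrightarrow\cdots .$$
*They are pairwise non-isomorphic and strongly proximal. In particular, $Y$ is also the Furstenberg boundary of $\mathrm{Homeo}(L)$.*

Here a flow is *strongly proximal* if the orbit closure of every probability measure contains a point mass. The *Furstenberg boundary* is the universal minimal strongly proximal flow.

The universality of $Y$ is the main theorem of [2]. We obtain it as a special case of Theorem A, without using [2]. To my knowledge, the other assertions are new.

The proof of Theorem A spreads a slowly decaying sequence over a homogeneous set given by Ramsey's theorem. This device comes from Banach space Ramsey theory; see Gowers [7], Odell–Rosenthal–Schlumprecht [13] and Matoušek–Rödl [12]. Here the sequence is indexed by a free group. Its Cayley tree lets us construct the sequence using (H), and a left-invariant order lets us apply Ramsey's theorem.

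## 2. Proof of Theorem A

We use the finite Ramsey theorem, the existence of left-invariant linear orders on free groups, and Pestov's theorem quoted above.

Applying (H) with $u=\mathrm{id}$ gives:

$$\text{if } u_m\in M \text{ and } u_mX\to X,\text{ then there are } g_m\in G \text{ with } d(g_m,u_m)\to0. \tag{1}$$

In particular, every surjective member of $M$ is a uniform limit of elements of $G$.

Let $\mathcal P$ be the set of continuous nondecreasing paths $\alpha:[0,1]\to\mathcal A$ with $\alpha(0)=\{o\}$ and $\alpha(1)=X$. Put
$$d_\infty(\alpha,\beta)=\sup_t d_H(\alpha(t),\beta(t)).$$
The group $G$ acts on $\mathcal P$ by $(g\alpha)(t)=g(\alpha(t))$.

Fix a $G$-flow $Z$. For a continuous pseudometric $\rho$ on $Z$, let
$$\omega_\rho(\varepsilon)=\sup\{\rho(gz,z):z\in Z,\ g\in G,\ d(g,\mathrm{id})<\varepsilon\}.$$
By compactness, $\omega_\rho(\varepsilon)\to0$ as $\varepsilon\to0$. Since $d$ is right-invariant on $G$,

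$$f,f'\in G,\quad d(f,f')<\varepsilon\quad\Longrightarrow\quad \rho(fz,f'z)\le\omega_\rho(\varepsilon)\ \text{ for all } z\in Z. \tag{2}$$

A *requirement* is a tuple $(g,\alpha,\beta,\varepsilon,\rho)$, where $g\in G$, $\alpha,\beta\in\mathcal P$, $\varepsilon>0$, $\rho$ is a continuous pseudometric on $Z$, and
$$d_\infty(g\alpha,\beta)<\delta(\varepsilon).$$
Let $\Omega\subseteq Z^{\mathcal P}$ be the compact set of functions $\Psi$ such that, for every requirement,

$$\rho(g\Psi(\alpha),\Psi(\beta))\le\omega_\rho(\varepsilon). \tag{3}$$

**Proposition 2.1.** *$\Omega$ is nonempty.*

*Proof.* By compactness of $Z^{\mathcal P}$, it suffices to satisfy a finite set $E$ of requirements up to an additive error $2\eta$, for arbitrary $\eta>0$. List the distinct paths that occur as $\alpha_1,\dots,\alpha_m$, and write
$$e=(g_e,\alpha_{i(e)},\alpha_{j(e)},\varepsilon_e,\rho_e)\qquad(e\in E).$$
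Let $\Gamma$ be the free group on the set $E$, with word length $|\cdot|$.

**Step 1: a decaying family of maps.** We construct $N\ge1$ and maps $u_i(w)\in M$, for $i\le m$ and $w\in\Gamma$, such that

* $u_i(1)$ is surjective;
* $u_i(w)=\mathbf 0$ whenever $|w|\ge N$;
* for all $e\in E$ and $w\in\Gamma$,

$$d\big(g_e\,u_{i(e)}(w),\ u_{j(e)}(ew)\big)<\varepsilon_e. \tag{4}$$

By uniform continuity of the paths, choose $N$ such that
$$d_H\big(g_e\alpha_{i(e)}(k/N),\ \alpha_{j(e)}(l/N)\big)<\delta(\varepsilon_e)$$
for all $e\in E$ and all integers $0\le k,l\le N$ with $|k-l|\le1$. Choose $a_{i,k}\in M$ with image so close to $\alpha_i(k/N)$ that these finitely many strict inequalities persist:

$$d_H\big(g_ea_{i(e),k}X,\ a_{j(e),l}X\big)<\delta(\varepsilon_e)\qquad(|k-l|\le1). \tag{5}$$

We take $a_{i,0}=\mathbf 0$ and $a_{i,N}=\mathrm{id}$. Put $k(w)=\max\{N-|w|,0\}$, so that $|k(ew)-k(w)|\le1$.

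Form a graph on $\{1,\dots,m\}\times\Gamma$ with one edge for each pair $(e,w)$, joining $(i(e),w)$ to $(j(e),ew)$. Projection to $\Gamma$ maps this graph to the Cayley tree of $\Gamma$, injectively on edges. A tree has no nontrivial closed walk without repeated edges, so our graph is a forest.

Choose a root in each component. Working outward from the roots, we define
$$u_i(w)=a_{i,k(w)}h_{i,w},\qquad h_{i,w}\in G.$$
At a root, take $h_{i,w}=\mathrm{id}$. Suppose the map at one end of an edge has been defined. Right multiplication by $G$ does not change images. Therefore (5) and (H) let us choose the factor $h$ at the other end so that (4) holds on that edge. This works in either direction along the edge.

Each edge is treated exactly once, so (4) holds everywhere. The other two properties follow from the choice of $a_{i,0}$ and $a_{i,N}$.

**Step 2: spreading the family.** Fix a left-invariant linear order on $\Gamma$, and enumerate
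$$B=\{w:|w|<N\}=\{w_1<\dots<w_n\}.$$
Partition $Z$ into finitely many sets, say $r$, each of diameter at most $\eta$ for all the pseudometrics $\rho_e(\cdot,\cdot)$ and $\rho_e(g_e\cdot,g_e\cdot)$. Choose $\nu$ so that every colouring of the $n$-element subsets of $\{1,\dots,\nu\}$ with $r^m$ colours has a homogeneous set of size $2n$.

For $s=\{s_1<\dots<s_n\}\subseteq\{1,\dots,\nu\}$, define
$$U_i(s)=(\cdots(x_1*x_2)*\cdots)*x_\nu,$$
where $x_{s_l}=u_i(w_l)$ for $l\le n$, and all other entries are $\mathbf 0$. One entry is $u_i(1)$, so $U_i(s)$ is surjective.

We claim that for each $e\in E$, every set $H\subseteq\{1,\dots,\nu\}$ of size $2n$ has $n$-element subsets $s,s'$ with

$$d\big(g_eU_{i(e)}(s),\ U_{j(e)}(s')\big)<\varepsilon_e. \tag{6}$$

Let $W=B\cup e^{-1}B$, and choose an increasing injection $\theta:W\to H$. Put $s=\theta(B)$ and $s'=\theta(e^{-1}B)$.

For $w\in W$, the entry of $U_{i(e)}(s)$ in position $\theta(w)$ is $u_{i(e)}(w)$. This includes the case $w\notin B$, when both are $\mathbf 0$. Left multiplication by $e$ is an order isomorphism $e^{-1}B\to B$. Hence the entry of $U_{j(e)}(s')$ in position $\theta(w)$ is $u_{j(e)}(ew)$. Outside $\theta(W)$, all entries of both are $\mathbf 0$. Since $g_e\mathbf 0=\mathbf 0$, inequality (6) follows from (4) and (J).

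**Step 3: colouring.** By (1), choose $f_i(s)\in G$ so close to $U_i(s)$ that each of the finitely many true inequalities of the form (6) remains true with $f$ in place of $U$.

Fix $z_0\in Z$. Colour $s$ by the list of partition cells containing $f_1(s)z_0,\dots,f_m(s)z_0$. Take a homogeneous set $H$ of size $2n$ and an $n$-element set $s_0\subseteq H$. Define
$$\Psi(\alpha_i)=f_i(s_0)z_0,$$
and define $\Psi$ arbitrarily on other paths.

Let $e\in E$, and choose $s,s'\subseteq H$ satisfying (6). By (2),
$$\rho_e\big(g_ef_{i(e)}(s)z_0,\ f_{j(e)}(s')z_0\big)\le\omega_{\rho_e}(\varepsilon_e).$$
By homogeneity, replacing $s$ and $s'$ by $s_0$ increases the left side by at most $2\eta$. So $\Psi$ satisfies each $e\in E$ up to error $2\eta$. ∎

Taking $\beta=g\alpha$ and letting $\varepsilon\to0$ in (3) shows that every $\Psi\in\Omega$ is $G$-equivariant. Taking $g=\mathrm{id}$ shows that $\Omega$ is uniformly equicontinuous.

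The group $\mathrm{Homeo}_+[0,1]$ acts on $\Omega$ by
$$(\varphi\Psi)(\alpha)=\Psi(\alpha\circ\varphi),$$
because reparametrization preserves $d_\infty$ and commutes with $G$. This action is jointly continuous, since $\Omega$ is equicontinuous and $\varphi\mapsto\alpha\circ\varphi$ is continuous for each $\alpha$. By Pestov's theorem it has a fixed point. Thus there is a continuous $G$-map $\Psi:\mathcal P\to Z$ that is invariant under reparametrization.

Fix a Whitney map $\sigma:\mathcal C(X)\to[0,1]$. This is a continuous, strictly increasing map that vanishes on singletons and has $\sigma(X)=1$. For $C\in\Lambda$, the restriction $\sigma|_C$ is a homeomorphism onto $[0,1]$. Let $\alpha_C\in\mathcal P$ be its inverse.

If $C_n\to C$ and $t_n\to t$, every limit point of $\alpha_{C_n}(t_n)$ belongs to $C$ and has $\sigma$-value $t$, so it equals $\alpha_C(t)$. Hence $C\mapsto\alpha_C$ is continuous for $d_\infty$. Finally, $\alpha_{gC}$ is a reparametrization of $g\alpha_C$. Therefore $C\mapsto\Psi(\alpha_C)$ is a continuous $G$-map $\Lambda\to Z$. This proves Theorem A. ∎

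## 3. The pseudo-arc

The pseudo-arc $P$ is the nondegenerate chainable hereditarily indecomposable continuum. Recall that a nondegenerate continuum is chainable if and only if it has maps onto an arc with arbitrarily small fibres. Fix $o\in P$. We use the following published results.

**(P1)** (Bing [4].) $P$ is homogeneous, and every point lies in the first link of arbitrarily fine chain covers. Consequently there are continuous surjections $p:P\to[0,1]$ with $p(o)=0$ and arbitrarily small fibres.

**(P2)** (Effros [6].) For each $\eta>0$ there is $\theta>0$ such that, if $d(x,o)<\theta$, some homeomorphism $\psi$ of $P$ satisfies $\psi(o)=x$ and $d(\psi,\mathrm{id})<\eta$. Equivalently, the map $\mathrm{Homeo}(P)\to P$, $g\mapsto g(o)$, is open.

**(P3)** (Irwin–Solecki [10, Theorem 4.4]; the first assertion is due to Mioduszewski.) Every chainable continuum $K$ is a continuous image of $P$. If $f,f':P\to K$ are continuous surjections, then $f'$ is a uniform limit of maps $f\varphi$ with $\varphi\in\mathrm{Homeo}(P)$.

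**(P4)** (The mountain climbing theorem [9].) If $a,a':[0,1]\to[0,1]$ are piecewise linear, have no constant pieces, and fix $0$ and $1$, then $ab=a'b'$ for some continuous $b,b':[0,1]\to[0,1]$ fixing $0$ and $1$.

Suppose that in (P4) the maps $a,a'$ are surjective and fix $0$, but do not necessarily fix $1$. We still obtain continuous surjections $b,b'$ fixing $0$ with $ab=a'b'$. Indeed, first precompose $a$ with a piecewise linear surjection without constant pieces that fixes $0$ and sends $1$ into $a^{-1}(1)$. Do the same for $a'$, and then apply (P4).

In this section, $G$ is the stabilizer of $o$ in $\mathrm{Homeo}(P)$, and $M$ is the set of all continuous self-maps of $P$ fixing $o$. We first prove a pointed form of (P3).

**Lemma 3.1.** *Let $f,f':P\to[0,1]$ be continuous surjections vanishing at $o$. Then $f'$ is a uniform limit of maps $fg$ with $g\in G$.*

*Proof.* Fix $0<\varepsilon<1$. Choose $\eta>0$ such that $f$ and $f'$ each vary by less than $\varepsilon$ between points at distance less than $\eta$. Take $\theta\le\eta$ as in (P2). By (P1) and compactness, there are a surjection $p:P\to[0,1]$ with $p(o)=0$ and a number $\kappa>0$ such that
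$$|p(x)-p(y)|<\kappa\quad\Longrightarrow\quad d(x,y)<\theta.$$

Take $n>1/\kappa$ and points $x_0=o,x_1,\dots,x_n$ with $p(x_k)=k/n$. The piecewise linear function $a_0$ with nodes $a_0(k/n)=f(x_k)$ satisfies $\|a_0p-f\|<\varepsilon$. Divide it by its maximum and perturb its values slightly. This gives a piecewise linear surjection $a$, without constant pieces, such that $a(0)=0$ and $\|ap-f\|<2\varepsilon$.

Obtain $a'$ from $f'$ in the same way. Choose surjections $b,b'$ fixing $0$ with $ab=a'b'$.

By (P3), there is a homeomorphism $\varphi$ of $P$ with
$$\|p\varphi-bp\|<\kappa\quad\text{and}\quad\|ap\varphi-abp\|<\varepsilon.$$
Then $p(\varphi(o))<\kappa$, so $d(\varphi(o),o)<\theta$. Choose $\psi$ as in (P2) with $\psi(o)=\varphi(o)$, and put $g=\psi^{-1}\varphi\in G$. We have
$$\|fg-abp\|\le\|fg-f\varphi\|+\|f\varphi-ap\varphi\|+\|ap\varphi-abp\|<4\varepsilon.$$
Similarly, some $g'\in G$ satisfies $\|f'g'-a'b'p\|<4\varepsilon$. Thus $\|fg(g')^{-1}-f'\|<8\varepsilon$. ∎

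**Lemma 3.2.** *Axioms (H) and (J) hold, and $\Lambda$ is a single point.*

*Proof.* For (H), fix $\varepsilon>0$. Choose $p$ as in (P1) and $\kappa>0$ such that $|p(x)-p(y)|<3\kappa$ implies $d(x,y)<\varepsilon$. Choose $\delta>0$ such that $d(x,y)<\delta$ implies $|p(x)-p(y)|<\kappa$.

Let $u,v\in M$ with $d_H(uP,vP)<\delta$. Then $puP=[0,a]$ and $pvP=[0,b]$ with $|a-b|<\kappa$. Put $c=\min\{a,b\}$. The functions $f=\min\{pu,c\}$ and $f'=\min\{pv,c\}$ map onto $[0,c]$ and vanish at $o$. By Lemma 3.1, or trivially if $c=0$, some $g\in G$ satisfies $\|fg-f'\|<\kappa$. Then $\|pug-pv\|<3\kappa$, so $d(ug,v)<\varepsilon$.

For (J), let $P\vee P$ be two copies of $P$ glued at $o$. With $p$ as in (P1), use $-p$ on one copy and $p$ on the other. This gives maps onto $[-1,1]$ with arbitrarily small fibres, so $P\vee P$ is chainable. By (P3) and homogeneity, there is a continuous surjection $q:P\to P\vee P$ sending $o$ to the gluing point. Define

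$$u*v=(u\vee v)\circ q, \tag{7}$$

where $u\vee v:P\vee P\to P$ equals $u$ on the first copy and $v$ on the second. All three properties in (J) are immediate.

Every nondegenerate subcontinuum containing $o$ is chainable. By (P3) and homogeneity, it is the image of a member of $M$. By hereditary indecomposability, the subcontinua containing $o$ are nested. They therefore form the unique element of $\Lambda$. ∎

**Proof of Theorem B.** By Theorem A and Lemma 3.2, every $G$-flow has a fixed point.

Let $Z$ be a $\mathrm{Homeo}(P)$-flow, and let $z\in Z$ be fixed by $G$. The map $P\to Z$ given by $g(o)\mapsto gz$ is well defined and equivariant. It is continuous by (P2). The action on $P$ is transitive, hence minimal. So $P$ is the universal minimal flow.

Now let $x\ne x'$ and $y,y'$ be points of $P$. Take a surjection $p:P\to[0,1]$ with small fibres. By Tietze's theorem and connectedness, there is a continuous surjection $f:P\to[0,1]$ with $f(x)=p(y)$ and $f(x')=p(y')$. By (P3), some homeomorphism $g$ makes $pg$ close to $f$. Then $(gx,gx')$ is close to $(y,y')$.

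Thus every pair of distinct points has a dense orbit in $P^2$. The only closed invariant equivalence relations on $P$ are therefore equality and $P^2$. Hence the only minimal flows are $P$ and the point. ∎

## 4. The Lelek fan

Let $\Delta$ be the Cantor set. The Cantor fan is $\Delta\times[0,1]$ with $\Delta\times\{0\}$ collapsed to the top $o$. We say that $(c,h)$ lies *over* $c$ and has *height* $h$. The Lelek fan $L$ is a nondegenerate subcontinuum of the Cantor fan whose endpoints are dense.

A *leg* of $L$ is a nonempty set $L\cap(\{c\}\times(0,1])$. Every nonempty open subset of $L$ contains infinitely many endpoints, so it meets infinitely many legs.

Write $x\preceq y$ if $x$ lies on the arc $[o,y]$. A *subfan* is a subcontinuum containing $o$, or equivalently a nonempty closed downward closed set. Let $\ell(K)$ be the number of legs meeting a subfan $K$. For each $k$, the set $\{K:\ell(K)\le k\}$ is closed.

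Call a map between fans *admissible* if it is continuous and preserves the top and $\preceq$. We use one published result.

**(L)** (Bartošová–Kwiatkowska [1, Theorem 2.12].) Let $T$ be a subfan of the Cantor fan with at least three legs. There is an admissible surjection $L\to T$. If $f,f':L\to T$ are admissible surjections, then $f'$ is a uniform limit of maps $fg$ with $g\in\mathrm{Homeo}(L)$.

In this section $G=\mathrm{Homeo}(L)$, and $M$ is the set of admissible self-maps of $L$. Homeomorphisms fix $o$ and send $[o,x]$ to $[o,gx]$, so $G\subseteq M$.

### 4.1. Verification of the axioms

A *marker* is a triple $(x,A,y)$, where $A$ is a subfan of $L$, $x\in L\setminus A$, and $y\in L$.

**Lemma 4.1.** *Let $(x_r,A_r,y_r)$ be finitely many markers, with the points $x_r$ on distinct legs. There is $u\in M$ such that, for every subfan $K$,*
$$uK=\bigcup_r[o,y_r(K)],\qquad y_r(K)\preceq y_r,$$
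*where $y_r(K)=o$ if $K\subseteq A_r$, and $y_r(K)=y_r$ if $x_r\in K$.*

*Proof.* Write $x_r=(c_r,h_r)$. Each $A_r$ is closed and downward closed. So there are disjoint clopen sets $V_r\ni c_r$ and numbers $0<a_r<h_r$ such that $A_r$ has no point of height at least $a_r$ over $V_r$.

Over $V_r$, let $u$ send heights at most $a_r$ to $o$, heights in $[a_r,h_r]$ linearly onto $[o,y_r]$, and greater heights to $y_r$. Send all remaining points to $o$. ∎

**Lemma 4.2.** *Axioms (H) and (J) hold, and $\Lambda=Y$.*

*Proof.* Finite unions of arcs $[o,y]$ are dense among subfans. By Lemma 4.1 they are images of members of $M$, so $\Lambda=Y$.

By (L), there is an admissible surjection $q:L\to L\vee L$. Formula (7) gives (J).

For (H), fix $\varepsilon>0$. A sufficiently fine clopen partition of $\Delta$ induces an admissible map $p:L\to T$ with fibres of diameter less than $\varepsilon$. Here $T$ is a finite fan with at least three legs, all of length $1$, and carries the path metric $d_T$. Choose $0<\kappa<1$ and $\delta>0$ such that
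$$d_T(px,py)<7\kappa\Rightarrow d(x,y)<\varepsilon,\qquad d(x,y)<\delta\Rightarrow d_T(px,py)<\kappa.$$

Let $u,v\in M$ with $d_H(uL,vL)<\delta$. Put $A=puL$ and $B=pvL$. Let $S\subseteq T$ consist of the points of height at most $\kappa$, and put $T'=(A\cap B)\cup S$. The retraction $r:T\to T'$ that truncates the legs moves each point of $A\cup B$ by less than $\kappa$.

We modify $rpu$ to make it onto $T'$. Choose finitely many points of $L$ that it sends to the tips of the legs of $A\cap B$. There are endpoints of $L$ arbitrarily near $o$ and off the legs of the chosen points. By compactness, all legs near a short leg are short. So there is a clopen set $V\subseteq\Delta$ that carries a leg of $L$, carries none of the chosen points, and over which $rpu$ takes values in $S$.

Split $V$ into as many clopen sets as $T$ has legs, each carrying a leg of $L$. By rescaling heights, map the corresponding parts of $L$ onto the respective legs of $S$. Elsewhere keep $rpu$. This gives an admissible surjection $f:L\to T'$ with $d_T(f,pu)<3\kappa$.

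In the same way, obtain $f':L\to T'$ with $d_T(f',pv)<3\kappa$. By (L), some $g\in G$ has $d_T(fg,f')<\kappa$. Then $d_T(pug,pv)<7\kappa$, so $d(ug,v)<\varepsilon$. ∎

### 4.2. Minimality and strong proximality

For a word $\mathbf y=y_1\cdots y_n$ whose letters are points of $L$, put
$$K_{\mathbf y}=\{o\}\cup\bigcup_i[o,y_i].$$
Let $C_{\mathbf y}$ be the order arc from $\{o\}$ to $K_{\mathbf y}$ that grows first along $[o,y_1]$, then along $[o,y_2]$, and so on. It is the only order arc from $\{o\}$ to $K_{\mathbf y}$ that contains all the sets $K_{y_1\cdots y_i}$.

**Lemma 4.3.** *Every order arc $C$ from $\{o\}$ to a subfan $K$ is a limit of arcs $C_{\mathbf y}$ with $K_{\mathbf y}\to K$. If $\ell(K)<\infty$, we can require $K_{\mathbf y}=K$.*

*Proof.* Choose members $\{o\}=K_0\subseteq\dots\subseteq K_m=K$ of $C$ with consecutive distances less than $\eta$. Let $\mathbf y$ list a finite $\eta$-net of $K_1$, then one of $K_2$, and so on. If $\ell(K)<\infty$, include the tips of the legs of $K$ in the last net.

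Let $N_j$ be the subfan generated by the first $j$ nets. Every member of $C$ or of $C_{\mathbf y}$ lies between some $N_j\in C_{\mathbf y}$ and $K_{j+1}\in C$. These two sets are at distance less than $2\eta$. ∎

**Proposition 4.4.** *For every Borel probability measure $\mu$ on $Y$ and every $D\in Y$, the point mass at $D$ lies in the closure of $G\mu$.*

*Proof.* By Lemma 4.3 and (1), it suffices to prove the following. For every word $\mathbf y=y_1\cdots y_n$ and every $0<\eta<1$, some $u\in M$ satisfies
$$\mu\{C:uC=C_{\mathbf y}\}>1-\eta.$$

Fix $h>0$ smaller than the maximal height in $L$, and put $h_i=ih/n$. Call a clopen set $V\subseteq\Delta$ *tall* if $L$ has a point of height greater than $h$ over $V$. Nonempty open subsets of $L$ meet infinitely many legs, so a tall set has arbitrarily many disjoint tall subsets.

We choose tall sets $\Delta=V_0\supseteq V_1\supseteq\dots\supseteq V_n$. Given $V_{i-1}$, let $K_i(C)$ be the least member of $C$ containing a point of height $h_i$ over $V_{i-1}$. Put
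$$S_i(C)=\{c\in V_{i-1}:(c,h_i)\in K_i(C)\}\ne\emptyset.$$
For disjoint clopen sets $V$, the Borel events $\{C:S_i(C)\subseteq V\}$ are disjoint. So we can choose a tall $V_i\subseteq V_{i-1}$ for which this event has measure less than $\eta/n$.

Over $V_{i-1}\setminus V_i$, let $u$ send heights at most $h_{i-1}$ to $o$, heights in $[h_{i-1},h_i]$ linearly onto $[o,y_i]$, and greater heights to $y_i$. Over $V_n$, let $u$ take the value $o$.

The set $K_i(C)$ is a limit of smaller members of $C$, so it has no point above height $h_i$ over $V_{i-1}$. In particular, the sets $K_i(C)$ increase with $i$. With probability greater than $1-\eta$, we have $S_i(C)\not\subseteq V_i$ for all $i$. For such $C$, we get $uK_i(C)=K_{y_1\cdots y_i}$ for all $i$, and hence $uC=C_{\mathbf y}$. ∎

Thus $Y$ is minimal and strongly proximal. By Theorem A and Lemma 4.2, it is the universal minimal flow. This recovers the theorem of [2]. It remains to find the closed invariant equivalence relations on $Y$.

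### 4.3. The factors of $Y$

A *tail from $K$* is an order arc from $K$ to $L$. So $(C,D)\in R_k$ means that $C$ and $D$ share a tail from some $K$ with $\ell(K)\le k$.

Each $R_k$ is an invariant equivalence relation. It is closed, because limits of tails are tails and $\{\ell\le k\}$ is closed. The relation $R_1$ is equality.

The inclusions $R_{k-1}\subseteq R_k$ are strict. Indeed, let the word $\mathbf yst$ consist of $k$ points on distinct legs, and let $Q$ be a tail from $K_{\mathbf yst}$. Then
$$(C_{\mathbf yst}\cup Q,\ C_{\mathbf yts}\cup Q)\in R_k\setminus R_{k-1}.$$
Also, $\bigcup_kR_k$ is dense in $Y^2$. This follows from Lemma 4.3 by considering pairs $(C_{\mathbf{yz}}\cup Q,\ C_{\mathbf{zy}}\cup Q)$.

We use the following observation to choose markers.

**(W)** *Given $C\in Y$, a nonempty open set $O\subseteq L$ and finitely many legs, some $K\in C$ contains a point of $O$ off those legs but does not contain all of $O$.*

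To see this, note that the least member of $C$ containing $O$ is a limit of smaller members. One of these meets the nonempty open set obtained from $O$ by removing $o$ and the given legs.

**Proposition 4.5.** *Let $k\ge2$. If a closed invariant equivalence relation $R$ on $Y$ strictly contains $R_{k-1}$, then it contains $R_k$.*

*Proof.* Fix $(C,D)\in R\setminus R_{k-1}$. By (1),

$$u_m\in M,\quad u_mL\to L,\quad (u_mC,u_mD)\to(C',D')\quad\Longrightarrow\quad(C',D')\in R. \tag{8}$$

All marker points below are chosen on distinct legs.

**Case 1: there are $A\in C$ and $B\in D$, both different from $L$, with $A\cup B=L$.**

Let $\mathbf y=y_1\cdots y_n$ and $\mathbf z$ be words. Apply (W) repeatedly, starting with the open set $L\setminus B\subseteq A$. We obtain members
$$\{o\}=A_0\subset A_1\subset\dots\subset A_n\subseteq A$$
of $C$ and points $x_i\in A_i\setminus(A_{i-1}\cup B)$. Use the markers $(x_i,A_{i-1}\cup B,y_i)$. Symmetrically, choose members $B_j\subseteq B$ of $D$ and markers $(x'_j,B_{j-1}\cup A,z_j)$.

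For the map $u$ given by Lemma 4.1, $uC$ begins with $C_{\mathbf y}$ and $uD$ begins with $C_{\mathbf z}$. Lemma 4.3 and (8) now give $R=Y^2$.

**Case 2: no two proper members of $C$ and $D$ cover $L$.**

*Step 1. There are incomparable $A\in C$ and $B\in D$ with $\ell(A),\ell(B)\ge k$.*

Let $A^*$ and $B^*$ be the largest members of $C$ and $D$ that meet at most $k-1$ legs. Suppose the assertion fails. Taking limits, every member of $C$ containing $A^*$ is comparable with every member of $D$ containing $B^*$. Say $A^*\subseteq B^*$.

Then each member of $D$ containing $B^*$ is comparable with all members of $C$, so it belongs to $C$ by maximality. In particular $B^*\in C$, and hence $B^*=A^*$. So $C$ and $D$ share a tail from $A^*$. This contradicts $(C,D)\notin R_{k-1}$.

For words with $K_{\mathbf y}=K_{\mathbf z}$, write $\mathbf y\equiv\mathbf z$ if
$$(C_{\mathbf y}\cup Q,\ C_{\mathbf z}\cup Q)\in R\quad\text{for every tail $Q$ from $K_{\mathbf y}$.}$$
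This is an equivalence relation. It is preserved by appending the same word on the right.

*Step 2. If $\mathbf y$ has length $k-2$ and $s,t\in L$, then $\mathbf yst\equiv\mathbf yts$.*

Choose $a\in A\setminus B$ and $b\in B\setminus A$. They lie on distinct legs, since $A$ and $B$ are downward closed. Use the markers $(a,B,s)$ and $(b,A,t)$.

Avoiding these two legs, choose $k-2$ legs meeting $A$ and $k-2$ legs meeting $B$. Enumerate the two lists so that any leg on both has the same index in both. For each $i\le k-2$, add markers of the form $(x,\{o\},y_i)$ as follows. If the two $i$-th legs coincide, use one point of $A\cap B$ on that leg. Otherwise use a point of $A$ on the first and a point of $B$ on the second.

Now let $\mathbf w$ be any word, and write $st\mathbf w=v_1\cdots v_n$. By (W) and the assumption of Case 2, we can inductively choose proper members
$$A=A_0\subset\dots\subset A_n\ \text{ of } C,\qquad B=B_0\subset\dots\subset B_n\ \text{ of } D,$$
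and points $x_i\in A_i$ and $x_i'\in B_i$, both outside $A_{i-1}\cup B_{i-1}$. Add the markers
$$(x_i,\ A_{i-1}\cup B_{i-1},\ v_i),\qquad(x'_i,\ A_{i-1}\cup B_{i-1},\ v_i).$$
The map $u$ given by Lemma 4.1 satisfies
$$uA=K_{\mathbf ys},\qquad uB=K_{\mathbf yt},\qquad uL=K_{\mathbf yst\mathbf w},$$
$$uA_i=uB_i=K_{\mathbf yv_1\cdots v_i}\qquad(2\le i\le n).$$
So $uC$ agrees with $C_{\mathbf yst\mathbf w}$ from $K_{\mathbf ys}$ onward, and $uD$ agrees with $C_{\mathbf yts\mathbf w}$ from $K_{\mathbf yt}$ onward.

Let $Q$ be a tail from $K_{\mathbf yst}$. Choose words $\mathbf w_m$ with $C_{\mathbf w_m}\to C_{\mathbf yst}\cup Q$, and let $u_m$ be the corresponding maps. From $K_{\mathbf yst}$ onward, both $u_mC$ and $u_mD$ equal
$$\{K_{\mathbf yst}\cup K:K\in C_{\mathbf w_m}\},$$
and this converges to $Q$. Pass to a subsequence along which $(u_mC,u_mD)$ converges. By (8), the limit $(C',D')$ lies in $R$.

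Since $\ell(K_{\mathbf ys}),\ell(K_{\mathbf yt})\le k-1$, both $(C',\,C_{\mathbf yst}\cup Q)$ and $(D',\,C_{\mathbf yts}\cup Q)$ lie in $R_{k-1}\subseteq R$. Transitivity proves Step 2.

*Step 3. $R_k\subseteq R$.*

Inserting or deleting the letter $o$ does not change $C_{\mathbf y}$. So Step 2 also holds for shorter words $\mathbf y$. Consequently, permuting the first $k$ letters of a word does not change its $\equiv$-class.

Let $\ell(K)\le k$ and $K_{\mathbf y}=K$. Delete all letters $o$ from $\mathbf y$. If more than $\ell(K)$ letters remain, two of the first $\ell(K)+1$ lie on the same leg. Permute the first $k$ letters to make these two adjacent. Then replace the pair by its higher point, which does not change the order arc. Repeating this reduces $\mathbf y$ to a list of the tips of the legs of $K$. All such lists are equivalent.

Thus all words $\mathbf y$ with $K_{\mathbf y}=K$ are equivalent. By Lemma 4.3 and closedness of $R$, any two elements of $Y$ that share a tail from $K$ are $R$-related. ∎

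**Proof of Theorem C.** Every minimal flow is $Y/R$ for a closed invariant equivalence relation $R$, and $R\supseteq R_1$. By Proposition 4.5, either $R=R_k$ for some $k$, or $R$ contains every $R_k$. In the second case $R=Y^2$ by density. All these flows are strongly proximal, being factors of $Y$.

It remains to distinguish them. Let $\pi,\pi':Y\to Z$ be factor maps, and let $C\in Y$. Since $Z$ is strongly proximal, there is a net $(g_i)$ in $G$ along which $g_i\pi(C)$ and $g_i\pi'(C)$ have the same limit. So $\pi$ and $\pi'$ agree at a cluster point of $(g_iC)$. By minimality they agree everywhere.

Hence $Y/R\cong Y/R'$ implies $R=R'$. The relations $R_1\subsetneq R_2\subsetneq\cdots$ and $Y^2$ are distinct, so the listed flows are pairwise non-isomorphic. ∎

## References

1. D. Bartošová and A. Kwiatkowska, *Lelek fan from a projective Fraïssé limit*, Fund. Math. 231 (2015), 57–79.
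2. D. Bartošová and A. Kwiatkowska, *The universal minimal flow of the homeomorphism group of the Lelek fan*, Trans. Amer. Math. Soc. 371 (2019), 6995–7027.
3. G. Basso, A. Codenotti and A. Vaccaro, *Surfaces and other Peano continua with no generic chains*, Duke Math. J. 174 (2025), 3135–3196.
4. R. H. Bing, *A homogeneous indecomposable plane continuum*, Duke Math. J. 15 (1948), 729–742; and *Snake-like continua*, Duke Math. J. 18 (1951), 653–663.
5. J. Boroński and A. Kwiatkowska, *Universal minimal flows of the homeomorphism groups of pseudo-solenoids are non-metrizable*, arXiv:2607.02138.
6. E. G. Effros, *Transformation groups and $C^*$-algebras*, Ann. of Math. 81 (1965), 38–55.
7. W. T. Gowers, *Lipschitz functions on classical spaces*, European J. Combin. 13 (1992), 141–151.
8. Y. Gutman, T. Tsankov and A. Zucker, *Universal minimal flows of homeomorphism groups of high-dimensional manifolds are not metrizable*, Math. Ann. 379 (2021), 1605–1622.
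9. T. Homma, *A theorem on continuous functions*, Kōdai Math. Sem. Rep. 4 (1952), 13–16.
10. T. Irwin and S. Solecki, *Projective Fraïssé limits and the pseudo-arc*, Trans. Amer. Math. Soc. 358 (2006), 3077–3096.
11. S. Iyer, *Universal minimal flows of homeomorphism groups of continua*, arXiv:2606.20407.
12. J. Matoušek and V. Rödl, *On Ramsey sets in spheres*, J. Combin. Theory Ser. A 70 (1995), 30–44.
13. E. Odell, H. Rosenthal and Th. Schlumprecht, *On weakly null FDD's in Banach spaces*, Israel J. Math. 84 (1993), 333–351.
14. V. Pestov, *On free actions, minimal flows, and a problem by Ellis*, Trans. Amer. Math. Soc. 350 (1998), 4149–4165.
15. V. Uspenskij, *On universal minimal compact $G$-spaces*, Topology Proc. 25 (2000), 301–308.
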